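\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\title{Random chains, KPZ exponents and high dimensional space-time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least action $T_n$ of a path through $n$ layers of Poisson points in $d$ transverse dimensions, with a quadratic kinetic cost. This is a directed polymer at zero temperature. It is also the threshold for a causal interval in Minkowski space, sprinkled along equally spaced null hyperplanes, to contain a chain of $n$ points. It has long been predicted that, as the dimension grows, the fluctuation exponent of such models tends to $0$ and the wandering exponent tends to $1/2$. We prove both predictions for this model. For all large $d$, the action $T_n$ differs from a linear function of $n$ by $O(n^{\eps})$, with exponential tails, where $\eps=3\sqrt{\log\log d/\log d}$. The optimal path strays from the straight line by a distance of order between $n^{1/2}$ and $n^{(1+\eps)/2}$. The proof counts locally optimal paths, whose intensity we show to be log-concave.
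\end{abstract}

\section{Introduction}

Random points in a space-time are partially ordered by the causal relation. To first order, the longest chain between two events measures the proper time between them, \cite{BLMS,BB}. Bachmat, \cite{Ba1}, showed that the same problem governs the optimal scheduling of requests to a disk drive. His space-time is two dimensional, so chains are increasing subsequences and the error term can be estimated from the exact theory of \cite{BDJ,Jo}. No exact theory is available in higher dimensions. The size of the error there is raised as an open problem in the survey \cite{Ba2}, and current work on causal sets still relies on simulations and heuristics for it, \cite{IB}.

The question is common to first and last passage percolation, directed polymers and the growth models of Kardar, Parisi and Zhang (KPZ), see \cite{ADH}. The cost of an optimal path of $n$ steps in $d$ transverse dimensions is expected to deviate from a linear function by $n^{\chi_d}$, and the path is expected to stray from the straight line by $n^{\xi_d}$. In the solvable models $\chi_1=1/3$ and $\xi_1=2/3$. Comparison with polymers on trees, \cite{DS,CD}, leads to the prediction
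\[
\chi_d\longrightarrow 0,\qquad \xi_d\longrightarrow 1/2 \qquad (d\to\infty).
\]
The rigorous bounds are far from this. Concentration inequalities give $\chi_d\le 1/2$, \cite{Ke,Ta,Al}, and when the limit shape is curved they give $\xi_d\le 3/4$, \cite{NP}. See \cite{DEHP} for models with a quadratic cost. The variance bound has been improved by a logarithm, \cite{BKS}, and by a small power for rotationally invariant planar models, \cite{BSS}. We know of no non-degenerate optimal path model on $\R^d$ or ${\mathbb Z}^d$ for which the prediction has been proved.

We prove it for the following model. Take independent Poisson processes $\Pi_1,\ldots,\Pi_n$ on $\R^d\times[0,\infty)$. A particle leaves the origin, visits the position $y_m$ of one point $(y_m,w_m)$ of each process at unit time intervals, and returns to the origin. It pays $\frac12\int|\dot y|^2+\sum w_m$. Let $T_n$ be the least possible payment, let $\mu=\lim \E T_n/n$, and let $D_n$ be the largest distance of the optimal path from the origin. Variational problems of this form describe the randomly forced Burgers equation, \cite{BCK,Bk}. We show that for all sufficiently large $d$ and all $n$,
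\[
\E (T_n-\mu n)^2\le C_d\,n^{2\eps},\qquad c_d\,n^{1/2}\le \E D_n\le C_d\,n^{(1+\eps)/2},\qquad
\eps=3\sqrt{\frac{\log\log d}{\log d}} .
\]
Thus $\chi_d\le\eps$ and $1/2\le\xi_d\le(1+\eps)/2$. We do not assume that the exponents exist. We also show that $T_n$ solves a chain problem for a causal set in $(d+2)$ dimensional Minkowski space.

The proof counts the paths which no short detour can improve. We call them stable. A change of variables shows that there are many stable paths whose action is slightly above the optimum, with an entropy proportional to $d$. The intensity of stable paths is a log-concave function of their velocities and weights. This allows us to spread the action evenly along the paths, at a cost in entropy which does not depend on $d$. Suppose now that the fluctuations grow like a power of the scale. Then an evenly spread path has a good chance of beating all its competitors on any long stretch. Paths which do so are determined by a coarse record of their positions, and when $d$ is large there are too few such records.

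Several ingredients have precedents. Shear invariance is a standard tool, \cite{BCK,DEHP}. Coarse records of paths are used by Alexander, \cite{Al}, and record scales by Basu, Sidoravicius and Sly, \cite{BSS}. Keeping the action close to a linear function is suggested by the work of Brunet and Derrida on fronts, \cite{BD}. The log-concavity of Chernoff's density, \cite{BW}, is a one dimensional relative of our log-concavity statement. The lower bound on $D_n$ follows the approach of Licea, Newman and Piza, \cite{LNP}.

Our argument needs the quadratic cost. It does not cover points sprinkled throughout Minkowski space, increasing subsequences in a cube, or lattice percolation, although universality predicts the same exponents for them. It also does not decide whether $\chi_d$ vanishes in some finite dimension.

Section 2 sets up the problem and section 3 proves the main estimate. Section 4 gives the space-time formulation. The last section treats tails and transversal fluctuations. An appendix states the three standard results which we use.

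\section{The least action problem}

In this section we define the model and collect its elementary properties.

\subsection{Paths and their action}

Let $\Pi_m$, $m\in{\mathbb Z}$, be independent Poisson processes of unit intensity on $\R^d\times[0,\infty)$. We call $\Pi_m$ the $m$'th {\it layer} and denote the whole configuration by $\Pi$. A point $(y,w)$ has {\it position} $y$ and {\it weight} $w$. For integers $a<b$ and $x,x'\in\R^d$ let
\[
T_{a,b}(x,x')=\min\Big\{|y_{a+1}-x|^2+\frac12\sum_{m=a+2}^{b}|y_m-y_{m-1}|^2+|x'-y_b|^2+\sum_{m=a+1}^b w_m\Big\},
\]
where the minimum is over $(y_m,w_m)\in\Pi_m$, $a<m\le b$. The quadratic terms equal $\frac12\int|\dot y|^2$ for the piecewise linear motion which is at $x$ at time $a$, at $y_m$ at time $m-\frac12$ and at $x'$ at time $b$. We put $T_n=T_{0,n}(0,0)$.

All our minimization problems have a positive definite quadratic cost. Almost surely, only finitely many choices of points cost less than a given amount, and different choices have different costs. We will use this without further mention.

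Concatenation of motions gives
\begin{equation}\label{concat}
T_{a,c}(x,x'')\le T_{a,b}(x,x')+T_{b,c}(x',x'').
\end{equation}
Translating the $m$'th layer by an affine function of $m$ preserves the law of $\Pi$. Consequently
\begin{equation}\label{shear}
\tilde T_{a,b}(x,x')=T_{a,b}(x,x')-\frac{|x'-x|^2}{2(b-a)}
\end{equation}
is a stationary random field in $(x,x')$. We refer to this as {\it shear invariance}.

The variable $T_1$ has moments of all orders, and by (\ref{concat}) the limit $\mu=\lim\E T_n/n=\inf \E T_n/n$ exists. We put
\[
X_n=T_n-\mu n,\qquad B_n=\E X_n^+ .
\]
The sequence $B_n$ is subadditive. Since $\E X_n\ge0$ we have $\E|X_n|\le 2B_n$.

We also need paths with a free end. A {\it path} of length $n$ is any sequence $\gamma$ of points $(y_m,w_m)\in\R^d\times[0,\infty)$, $1\le m\le n$, with the convention $y_0=0$. It is {\it in} $\Pi$ if $(y_m,w_m)\in\Pi_m$ for all $m$. We describe it by its velocities $v_m=y_m-y_{m-1}$ and write $\gamma=(v,w)$. For a positive definite symmetric $n\times n$ matrix $G$, acting on each of the $d$ coordinates of $v$, let
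\[
A_G(\gamma)=\frac12\langle v,Gv\rangle+\sum_{m=1}^n w_m .
\]
The {\it action} of $\gamma$ is $A(\gamma)=A_I(\gamma)$. Let $F_n$ be the least action of a path of length $n$ in $\Pi$. Then
\begin{equation}\label{free}
\mu n\le \E F_n\le \E T_n .
\end{equation}
The upper bound holds since $F_n\le T_n$. For the lower bound, join $j$ optimal paths of length $n$, each starting where the previous one ended. Their displacements are i.i.d., symmetric and square integrable, so the final position $Y$ satisfies $\E|Y|^2=O(j)$. By (\ref{shear}), returning to the origin through $t=\lceil\sqrt j\rceil$ further layers costs $O(\sqrt j)$ on average. Hence $\mu jn\le \E T_{jn+t}\le j\E F_n+O(\sqrt j)$, and we let $j\to\infty$.

\subsection{Kinetic energy at a given scale}

Let $s\le n$ be powers of two. Let $P_s$ be the orthogonal projection which replaces $v$ by its average on each of the intervals $((i-1)s,is]$. Thus
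\[
|P_sv|^2=\frac1s\sum_i|y_{is}-y_{(i-1)s}|^2 .
\]
Let $\gamma^{(s)}$ be the path in $\Pi$ which minimizes $A(\gamma)-\frac14|P_sv|^2$, that is, $A_G$ for $G=I-\frac12P_s$. Let $Q_s$ be the value of $|P_sv|^2$ on $\gamma^{(s)}$. Every path in $\Pi$ satisfies $A(\gamma)-\frac14|P_sv|^2\ge F_n-\frac14Q_s$, or equivalently
\begin{equation}\label{key}
|P_sv|^2\le Q_s+4(A(\gamma)-F_n).
\end{equation}
Since $Q_s\le4F_n$, a diagonal argument provides an infinite set ${\cal N}$ of powers of two along which all the limits
\[
q_s=\lim_{n\in{\cal N}}\frac sn\,\E Q_s
\]
exist and are finite. We will estimate $B_s$ and $q_s$ together.

Let $\ell$ be a power of two. We cut a path of length $n=j\ell$ into the {\it blocks} $((i-1)\ell,i\ell]$, $1\le i\le j$. The action and the {\it radius} of the $i$'th block are
\[
\alpha_i=\sum_m\Big(w_m+\frac12|v_m|^2\Big),\qquad \rho_i=\max_m|y_m-y_{(i-1)\ell}|,
\]
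where $m$ runs over the block. Both are convex functions of $(v,w)$. The vector $y_m-y_{(i-1)\ell}$ is a sum of displacements over dyadic subintervals of the block, at most one of each length. Bounding each displacement by the root of the sum of squares of all those of its length, and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{radius}
\frac1j\sum_{i=1}^j\rho_i\le\sum_{s=1,2,4,\ldots,\ell}\Big(\ell\cdot\frac sn|P_sv|^2\Big)^{1/2}.
\end{equation}

\subsection{Stable paths}

Fix an integer $L$ and a path $\gamma$ of length $n$. Let $0\le a<b\le n$ with $2\le b-a\le L$. A {\it detour} on $(a,b)$ replaces the points of $\gamma$ in all the layers $a<m<b$ by points $(y_m+\eta_m,w'_m)$ of $\Pi_m\setminus\gamma$. We put $\eta_m=0$ for all other $m$, and $(\nabla\eta)_m=\eta_m-\eta_{m-1}$. The detour changes $A_G$ by
\begin{equation}\label{change}
\sum_{a<m<b}(w'_m-w_m)+\langle Gv,\nabla\eta\rangle+\frac12\langle\nabla\eta,G\nabla\eta\rangle .
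\end{equation}
We say that $\gamma$ is {\it stable} if no detour lowers its action $A$. We let $W_n(\gamma)$ be the probability that a fixed path $\gamma$ is stable. By the Mecke formula, $\int_U W_n\,dv\,dw$ is the expected number of stable paths in $\Pi$ which belong to a set $U$.

Suppose we cut $\gamma$ into two consecutive parts $\gamma',\gamma''$. If $\gamma$ is stable then so are both parts, and their detours use different layers. Hence
\begin{equation}\label{sub}
W_{n'+n''}(\gamma)\le W_{n'}(\gamma')\,W_{n''}(\gamma'').
\end{equation}

\section{Estimating the least action}

Throughout this section $C,C_1,C_2$ denote absolute constants. In particular they do not depend on $d$.

\subsection{Log-concavity}

Consider a finite family of finite sets $S$ of layers. For each $S$ let $\Psi_S$ be a continuous function on $(\R^d)^S$ which tends to $-\infty$ at infinity. Let $\Phi(\Psi)$ be the probability that
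\begin{equation}\label{constraints}
\sum_{m\in S}w'_m\ge\Psi_S\big((\eta_m)_{m\in S}\big)
\end{equation}
for all $S$ and all choices of points $(\eta_m,w'_m)\in\Pi_m$, $m\in S$.

\begin{theo}\label{logc}
$\Phi((1-t)\Psi+t\Psi')\ge\Phi(\Psi)^{1-t}\,\Phi(\Psi')^t$ for $0<t<1$.
\end{theo}

\noindent{\bf Proof}: Tile $\R^d$ by cubes of side $h$. In each layer and each cube keep only the point of least weight, and move it to the center of the cube. Let $\Phi_h$ be the probability of (\ref{constraints}) for the new points. Their positions are deterministic and their weights are i.i.d.\ exponential variables. Only finitely many cubes are relevant, since the inequalities are automatic where $\Psi_S$ and $\Psi'_S$ are negative. The inequalities for $(1-t)\Psi+t\Psi'$ are linear jointly in $t$ and the weights, and the weights have a log-concave density. By Pr\'ekopa's theorem the assertion holds for $\Phi_h$.

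For small $h$, only points in a fixed compact set can take part in a violation of (\ref{constraints}), either before or after they are moved. Almost surely there are finitely many such points, they lie in different cubes once $h$ is small enough, and no choice of them gives equality in (\ref{constraints}). Therefore $\Phi_h\to\Phi$ as $h\to0$. {\em q.e.d}

\begin{coro}\label{cor}
1) $W_n$ is a log-concave function of $(v,w)$.

2) $\Pr(X_n\ge t)$ is a log-concave function of $t$, and $\Pr(X_n\ge B_n)\ge e^{-2}$.
\end{coro}

\noindent{\bf Proof}: Translate each layer by $-y_m$. By (\ref{change}) we have $W_n(v,w)=\Phi(\Psi)$, where
\[
\Psi_{(a,b)}(\eta)=\sum_{a<m<b}w_m-\langle v,\nabla\eta\rangle-\frac12|\nabla\eta|^2 .
\]
This is affine in $(v,w)$, which proves 1).

The event $X_n\ge t$ also has the form (\ref{constraints}), with $\Psi$ affine in $t$. So $\varphi(t)=-\log\Pr(X_n\ge t)$ is convex. It is also nonnegative and nondecreasing, and $\varphi(X_n)$ is stochastically dominated by a standard exponential variable. Jensen's inequality gives $\varphi(0)\le\varphi(\E X_n)\le1$, and then $\varphi(B_n)\le\E\varphi(X_n^+)\le\E\varphi(X_n)+\varphi(0)\le2$. {\em q.e.d}

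\subsection{The choice of scales}\label{setting}

We fix $0<\eps\le1/2$ and powers of two $\ell,L,N$ with $\ell\ge2$ and $8\ell\le L\le N/4$. Blocks have length $\ell$ and detours have length at most $L$. We put
\[
K=N/\ell,\qquad J=N/L,
\]
and assume $K\ge1/\eps$. We also fix a number $M\ge2\E T_1$ such that
\begin{equation}\label{H}
B_s\le M(s/N)^\eps,\qquad q_s\le M(s/N)^\eps\qquad\mbox{for all } s\le N,
\end{equation}
where the second inequality refers to powers of two. Let
\[
r=C_1\eps^{-1}\sqrt{\ell MK^{-\eps}},
\]
where $C_1$ will be chosen in the proof of theorem \ref{produce}.

For ${\bf t}=(t_1,\ldots,t_j)$ with $t_i\in\R^2$, let $Z_j({\bf t})$ be the integral of $W_{j\ell}$ over the paths which satisfy $(\alpha_i,\rho_i)\le t_i$ coordinatewise for all $i$. The function $Z_j$ is nondecreasing. It is log-concave by corollary \ref{cor} and Pr\'ekopa's theorem. By (\ref{sub}),
\begin{equation}\label{subZ}
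Z_{j+j'}({\bf t},{\bf t}')\le Z_j({\bf t})\,Z_{j'}({\bf t}').
\end{equation}

We say that a path is {\it $\lambda$-regular} if all its blocks satisfy
\[
\alpha_i\le(\mu+\lambda M/N)\,\ell,\qquad\rho_i\le r .
\]
We denote the corresponding value of $Z_j$ by $Z_j[\lambda]$ and put
\[
\sigma(\lambda)=\liminf_{i\to\infty}\frac1i\log Z_{iK}[\lambda].
\]
This is the entropy, per $N$ layers, of stable $\lambda$-regular paths. It is concave and nondecreasing in $\lambda$. We will bound it from both sides.

\subsection{A combinatorial estimate}

\begin{theo}\label{upper}
Let $C_2=32+108C_1^2$. Suppose that
\begin{equation}\label{slack}
B_{s+2\ell}-\lambda Ms/N>C_2\,\eps^{-2}K^{-\eps}M
\end{equation}
for all integers $L/4\le s\le N/4$. Then $\sigma(\lambda)\le K^2+4d\log(2K)$.
\end{theo}

\noindent{\bf Proof}: Let $n=iN$. A {\it window} is a pair $a<b$ of multiples of $\ell$ in $[0,n]$ with $L/4\le b-a\le N/4$. There are at most $iK^2/4$ windows. We say that $\gamma$ is {\it protected} in the window if
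\[
T_{a,b}(x,x')>(\mu+\lambda M/N)(b-a)\quad\mbox{whenever } |x-y_a|\le6r,\ |x'-y_b|\le6r,
\]
where $T_{a,b}$ is computed in $\Pi\setminus\gamma$. We call $\gamma$ {\it good} if it is $\lambda$-regular, stable and protected in all windows.

We first show that a fixed path is protected in a given window with probability at least $1/16$. Let $s=b-a$ and let $U$ be the minimum of $\tilde T_{0,s}(x,x')$ over $|x|,|x'|\le6r$. By shear invariance, and since $T\ge\tilde T$, it is enough to show that $U-\mu s>\lambda Ms/N$ with this probability. Let the minimum be attained at $(x_*,x'_*)$. We join these two points to the origin through $\ell$ further layers on each side. By (\ref{concat}) and (\ref{shear}),
\[
T_{-\ell,s+\ell}(0,0)\le U+\tilde T_{-\ell,0}(0,x_*)+\tilde T_{s,s+\ell}(x'_*,0)+\frac{36r^2}{\ell}+\frac{72r^2}{s}.
\]
The new layers are independent of $(x_*,x'_*)$, so each of the two terms $\tilde T$ has the law of $T_\ell$. By Markov's inequality their sum exceeds $2\mu\ell+32B_\ell$ with probability at most $1/16$. We apply corollary \ref{cor} to the left side. With probability at least $e^{-2}-1/16>1/16$ we get
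\[
U-\mu s\ge B_{s+2\ell}-32B_\ell-108r^2/\ell\ge B_{s+2\ell}-C_2\,\eps^{-2}K^{-\eps}M>\lambda Ms/N .
\]

For a fixed path, stability and protection are decreasing events. By the Harris inequality and the Mecke formula, the expected number of good paths in $\Pi$ is at least
\begin{equation}\label{goodlow}
16^{-iK^2/4}\,Z_{iK}[\lambda].
\end{equation}

Next we bound this number from above. Choose a maximal $r/2$-separated set of centers in $\R^d$ and assign each point to a nearest center. This divides $\R^d$ into cells of diameter at most $r$. The {\it record} of a path consists of its last point $(y_n,w_n)$ and of the cells which it occupies at the multiples of $N/4$. We claim that different good paths in $\Pi$ have different records.

Suppose that $\gamma\ne\gamma'$ are good and have the same record. They agree at times $0$ and $n$. So there are times $a_0<b_0$, with $b_0-a_0\ge2$, at which they agree and between which they use different points in every layer. If $b_0-a_0\le L$ then each path provides a detour for the other, and the more expensive one is not stable. Hence $b_0-a_0>L$.

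The multiples of $N/4$ cut $[a_0,b_0]$ into pieces of length at most $N/4$. Since $N/4\ge L$, one of these pieces, say $[a_1,b_1]$, is longer than $L/2$. At both of its ends the two paths are within distance $r$ of each other. Let $a$ be the least multiple of $\ell$ with $a\ge a_1$, and let $b$ be the greatest one with $b<b_1$. Then $L/4\le L/2-2\ell\le b-a\le N/4$, so $(a,b)$ is a window. All radii are at most $r$, so the paths are within distance $5r$ at the times $a$ and $b$. The points $x=\frac12(y'_a+y'_{a+1})$ and $x'=y'_b$ are therefore within $6r$ of $y_a$ and $y_b$ respectively. In the layers $a<m\le b$ the path $\gamma'$ lies in $\Pi\setminus\gamma$, and its action there is at most $(\mu+\lambda M/N)(b-a)$. This action is an upper bound for $T_{a,b}(x,x')$, so $\gamma$ is not protected. The claim follows.

A regular path moves at most $Kr/4$ in $N/4$ steps. By comparing volumes, each cell of a record can be followed by at most $(K+5)^d\le(2K)^d$ cells. Given the last cell, the expected number of possible last points is bounded independently of $i$, since their weights are bounded. The expected number of good paths is thus $O((2K)^{4di})$ as $i\to\infty$. We compare this with (\ref{goodlow}). {\em q.e.d}

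\subsection{Producing stable paths}

We obtain stable paths from the minimizers of $A_G$ for two matrices $G$. Let $n\in{\cal N}$, $n\ge N$. The first matrix is
\[
G_1=I-\tfrac12P_N .
\]
The second is $G_2=I+R$, where $R$ is the symmetric matrix given by
\[
\langle v,Rv\rangle=\frac1L\sum_{0\le i<n/4L}\big\langle y_{(4i+2)L}-y_{(4i+1)L},\ y_{(4i+3)L}-y_{4iL}\big\rangle .
\]
A detour changes the position at no more than one multiple of $L$, so $\langle\nabla\eta,R\nabla\eta\rangle=0$. Hence both matrices satisfy
\begin{equation}\label{short}
\langle\nabla\eta,G\nabla\eta\rangle\le|\nabla\eta|^2\quad\mbox{for all detours.}
\end{equation}
The normalized increments $(y_{kL}-y_{(k-1)L})/\sqrt L$ are orthonormal coordinates on the range of $P_L$. In terms of three consecutive ones, each summand of $\langle v,Rv\rangle$ reads $\langle e_2,e_1+e_2+e_3\rangle$. This form has eigenvalues $0$ and $(1\pm\sqrt3)/2$. Therefore
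\begin{equation}\label{eig}
-0.4P_L\le R\le1.4P_L,\qquad\det G_2=(3/2)^{n/4L},\qquad\det G_1=2^{-n/N}.
\end{equation}
We put
\[
\lambda_1=-\frac{q_N}{8M},\quad h_1=-d,\qquad\qquad\lambda_2=50J^{1-\eps},\quad h_2=\frac{dJ}{10}.
\]

\begin{theo}\label{produce}
Let $\nu\in\{1,2\}$ and $G=G_\nu$. Let $\gamma=(v,w)$ minimize $A_G$ among paths of length $n=j\ell$ in $\Pi$, and let $\hat\gamma=(Gv,w)$. Then

1) The law of $\hat\gamma$ has a density which is at most $e^{-h_\nu n/N}\,W_n$.

2) Up to terms which vanish as $n\to\infty$ in ${\cal N}$, the blocks of $\hat\gamma$ satisfy
\[
\frac1j\sum_i\E\alpha_i\le(\mu+\lambda_\nu M/N)\,\ell,\qquad
\frac1j\sum_i\E\rho_i\le\frac r3,\qquad
\frac1j\sum_i\E|\alpha_i-\mu\ell|\le CM .
\]
\end{theo}

We do not claim that $\hat\gamma$ lies in $\Pi$. Only its law will be used.

\medskip
\noindent{\bf Proof}: By the Mecke formula, the density of $\gamma$ at $(v,w)$ is the probability that this fixed path is the minimizer once it is added to $\Pi$. In that event (\ref{change}) is nonnegative for all detours, and by (\ref{short}) so is
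\[
\sum_{a<m<b}(w'_m-w_m)+\langle Gv,\nabla\eta\rangle+\frac12|\nabla\eta|^2 .
\]
Each layer is invariant in law under translations, so the last event has probability $W_n(Gv,w)$. The map $v\mapsto Gv$ has Jacobian $(\det G)^d$. The density of $\hat\gamma$ is thus at most $(\det G)^{-d}W_n$, and 1) follows from (\ref{eig}).

We turn to the total action. Let $\Delta=A(\gamma)-F_n$. If $\nu=1$ then $\gamma=\gamma^{(N)}$ and $A_G(\gamma)\le F_n$, so $\Delta\le Q_N/4$. Since $G^2=I-\frac34P_N$,
\[
A(\hat\gamma)=A(\gamma)-\tfrac38Q_N\le F_n-\tfrac18Q_N .
\]
If $\nu=2$ we compare $A_G(\gamma)$ with the value of $A_G$ on the minimizer of $A$. By (\ref{key}) and (\ref{eig}),
\[
\Delta\le0.7Q_L+0.2(Q_L+4\Delta).
\]
Hence $\Delta\le4.5Q_L$ and $|P_Lv|^2\le19Q_L$. Since $G^2\le I+4.76P_L$,
\[
A(\hat\gamma)\le F_n+4.5Q_L+2.38\cdot19Q_L\le F_n+50Q_L .
\]
We take expectations and use $\E F_n/n\to\mu$ and (\ref{H}). This gives the first inequality of 2).

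For $s\le L$ the projection $P_s$ commutes with $G$, and $\|G\|\le2.4$. From (\ref{key}), the bounds on $\Delta$ and (\ref{H}) we get
\begin{equation}\label{kin}
\limsup_{n\in{\cal N}}\frac sn\,\E\big(|P_sv|^2+|P_sGv|^2\big)\le C\Big(q_s+\frac sLq_L+\frac sNq_N\Big)\le CM(s/N)^\eps .
\end{equation}
We insert this in (\ref{radius}) and sum the geometric series. The mean radius of $\hat\gamma$ is asymptotically at most $C\eps^{-1}\sqrt{\ell MK^{-\eps}}$. We choose $C_1$ to be three times this constant $C$, and obtain the second inequality.

For the third, define $c_i=\alpha_i-|y_{i\ell}-y_{(i-1)\ell}|^2/2\ell$ for any path. It depends only on $w$ and $v-P_\ell v$, so it has the same value on $\gamma$ and on $\hat\gamma$. We claim that
\begin{equation}\label{ci}
\E(c_i-\mu\ell)^+\le2M .
\end{equation}
We also have $\sum_ic_i\ge F_n-\frac12|P_\ell v|^2$. Together with (\ref{free}) and (\ref{kin}), the claim therefore bounds the average of $\E|c_i-\mu\ell|$ by $CM$. For $\hat\gamma$ we have $\sum_i|\alpha_i-c_i|=\frac12|P_\ell Gv|^2$, so the third inequality follows from (\ref{kin}).

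It remains to prove (\ref{ci}). Let $a=(i-1)\ell$, $b=i\ell$ and $c_i=c'_i+w_b$. We can write $A_G=c'_i+f$, where $f$ does not involve the points in the layers $a<m<b$. Choose the other points so as to minimize $f$. This choice is independent of those layers. Complete it so as to minimize $c'_i$, and let $c''$ be the resulting value of $c'_i$. Since $\gamma$ minimizes $c'_i+f$, we have $c'_i(\gamma)\le c''$. By shear invariance $c''$ has the law of the least cost from $0$ to $0$ through $\ell-1$ layers, with the first and last steps lasting one time unit instead of one half. That cost is at most $T_{\ell-1}$. Hence $\E(c'_i-\mu\ell)^+\le B_{\ell-1}\le M$.

To bound $w_b$, minimize $A_G$ while allowing the point in layer $b$ to have any position and weight $0$. Let $A^0$ be the minimum and $y^0$ the optimal position. Both are independent of $\Pi_b$. Moving this position by $x$ costs at most $\|G\||x|^2$, because the linear term vanishes at the minimum. Therefore
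\[
A^0+w_b\le A_G(\gamma)\le A^0+\min_{(y,w)\in\Pi_b}\big(w+2.4|y-y^0|^2\big).
\]
Since $T_1=\min(w+2|y|^2)$, we get $\E w_b\le2\E T_1\le M$. {\em q.e.d}

\subsection{Spreading the action evenly}

Theorem \ref{produce} controls the blocks only on average. Log-concavity turns this into control of every block, and the loss does not depend on $d$.

\begin{theo}\label{lower}
For $\nu=1,2$ we have $\sigma(\lambda_\nu+\eps/20)\ge h_\nu-CK\log K$.
\end{theo}

\noindent{\bf Proof}: Let $\tau=\eps M/(40K)$. For each block of $\hat\gamma$, round $\alpha_i$ up to $\mu\ell+\tau{\mathbb Z}$ and round $\rho_i$ up to $(r/3){\mathbb Z}$. Let ${\bf V}$ be the resulting random vector.

By comparison with a two-sided geometric law, an integer valued variable $Y$ has Shannon entropy at most $C+\log(1+\E|Y|)$. We use subadditivity of entropy, concavity of the logarithm, part 2 of theorem \ref{produce} and $K\ge1/\eps$. For large $n\in{\cal N}$ the entropy of ${\bf V}$ satisfies
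\[
H({\bf V})\le j\big(C+\log(1+CM/\tau)\big)\le Cj\log K .
\]
By part 1 of the same theorem, $\Pr({\bf V}={\bf t})\le e^{-h_\nu j/K}Z_j({\bf t})$ for every ${\bf t}$. We take logarithms, average over the law of ${\bf V}$ and apply Jensen's inequality to the concave function $\log Z_j$. From now on let ${\bf t}=\E{\bf V}$. Then
\begin{equation}\label{Zlow}
\log Z_j({\bf t})\ge h_\nu j/K-H({\bf V})\ge j\,(h_\nu/K-C\log K).
\end{equation}

The vector ${\bf t}$ need not be constant, so we average its translates. Fix $k$. In what follows the implied constants may depend on everything except $j$. The entries of ${\bf t}$ are nonnegative and their sum is $O(j)$. Since $W_\ell\le1$, the function $Z_1$ grows at most polynomially, so $\log Z_1(t_i)\le O(\log j)$. There are $k$ ways of cutting $\{1,\ldots,j\}$ into consecutive intervals of length $k$, with fewer than $k$ indices left over at each end. We apply (\ref{subZ}) to each of them and add the results. By concavity,
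\[
k\log Z_j({\bf t})\le\sum_{i=0}^{j-k}\log Z_k(t_{i+1},\ldots,t_{i+k})+O(\log j)\le(j-k+1)\log Z_k(\bar{\bf t})+O(\log j),
\]
where $\bar{\bf t}$ is the average of the vectors $(t_{i+1},\ldots,t_{i+k})$. Each of its $k$ entries is at most $\frac1{j-k+1}\sum_{i=1}^jt_i$. By theorem \ref{produce}, for large $j$ this is at most
\[
\big((\mu+\lambda_\nu M/N)\ell+2\tau,\ r\big).
\]
These are the bounds which define $(\lambda_\nu+\eps/20)$-regular paths. We divide by $j$, let $j\to\infty$ and use (\ref{Zlow}). This gives
\[
\log Z_k[\lambda_\nu+\eps/20]\ge k\,(h_\nu/K-C\log K)
\]
for every $k$, as required. {\em q.e.d}

\subsection{Estimating $B_n$}

We can now prove the main result.

\begin{theo}\label{main}
There is a $d_0$ such that the following holds for all $d\ge d_0$, with
\[
\eps=3\sqrt{\log\log d/\log d}.
\]
There is a constant $C_d$ such that $B_n\le C_dn^\eps$ for all $n$, and $q_s\le C_ds^\eps$ for all powers of two $s$. In particular,
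\[
\E|T_n-\mu n|\le2C_d\,n^{\eps}.
\]
\end{theo}

\noindent{\bf Proof}: Let $K$ be the largest power of two not exceeding $\sqrt d$, and let $J$ be the largest power of two not exceeding $K^{\eps/2}$. The quantity $K^{\eps/2}$ grows faster than any power of $\log d$, and $d^{\eps^2/4}=(\log d)^{9/4}$. Hence for large $d$ we have $\eps\le1/2$, $K\ge1/\eps$, $4\le J\le K/8$ and
\begin{equation}\label{param}
40C_2J<\eps^3K^\eps,\qquad\eps J^\eps\ge\tfrac12(\log d)^{7/4}.
\end{equation}

Let $\Lambda(t)$ be the largest of the ratios $B_s/s^\eps$ and $q_s/s^\eps$ with $s\le t$. Suppose that $\Lambda$ is unbounded. Then there are arbitrarily large $t$ for which this maximum is attained at $s=t$. Choose such a $t$, let $N$ be the power of two with $N\le t<2N$, and put
\[
M=\Lambda(t)N^\eps,\qquad L=N/J,\qquad\ell=N/K .
\]
If $t$ is large enough then all the assumptions of subsection \ref{setting} hold. We estimate $\sigma$ at
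\[
\lambda=\frac\eps{10}-\frac{q_N}{10M}.
\]

We begin with the lower bound. Let $\delta=\eps J^{\eps-1}/1000$. Then $\delta\lambda_2=\eps/20$ and $(1-\delta)\lambda_1\le-q_N/(10M)$, so
\[
(1-\delta)(\lambda_1+\eps/20)+\delta(\lambda_2+\eps/20)\le\lambda .
\]
Since $\sigma$ is concave and nondecreasing, theorem \ref{lower} gives
\begin{equation}\label{big}
\sigma(\lambda)\ge10^{-4}\eps J^\eps d-d-CK\log K .
\end{equation}

For the upper bound we claim that, for $L/4\le s\le N/4$,
\begin{equation}\label{margin}
B_{s+2\ell}-\lambda Ms/N\ge\frac{\eps Ms}{10N}.
\end{equation}
There are two cases. If $\Lambda(t)=q_t/t^\eps$ then $t=N$ and $q_N=M$. Thus $\lambda\le-\eps/10$, and (\ref{margin}) follows from $B_{s+2\ell}\ge0$.

Otherwise $\Lambda(t)=B_t/t^\eps$. Let $s'=s+2\ell\le t/2$ and divide $t$ by $s'$ with remainder. Subadditivity gives
\[
\Lambda(t)t^\eps=B_t\le\frac t{s'}B_{s'}+\Lambda(t)(t/2)^\eps .
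\]
Since $1-2^{-\eps}\ge\eps/2$ and $N\le t<2N$, we get $B_{s'}\ge\eps Ms'/(4N)$. Together with $\lambda\le\eps/10$ this proves (\ref{margin}).

The right side of (\ref{margin}) is at least $\eps M/(40J)$. By (\ref{param}) the hypothesis (\ref{slack}) holds, and theorem \ref{upper} gives $\sigma(\lambda)\le K^2+4d\log(2K)$. We compare this with (\ref{big}) and recall that $K^2\le d$. The result is $\eps J^\eps\le C\log d$, with $C$ absolute. For large $d$ this contradicts (\ref{param}). Hence $\Lambda$ is bounded. {\em q.e.d}

\section{Lorentzian geometry and the least action}

In this section we restate the result in terms of chains in a causal set. From now on $\eps$ is as in theorem \ref{main}, and $c_d,C_d$ denote positive constants which depend only on $d$.

Consider Minkowski space of dimension $d+2$, with light-cone coordinates $(u,z,y)\in\R\times\R\times\R^d$ and metric $ds^2=2\,du\,dz-|dy|^2$. When $u<u'$, the event $(u,z,y)$ causally precedes $(u',z',y')$ iff
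\[
z'-z\ge\frac{|y'-y|^2}{2(u'-u)} .
\]
On each null hyperplane $u=m-\frac12$ place an independent Poisson process of intensity $dz\,dy$. Almost surely no two points of one hyperplane are comparable. A chain between $(0,0,0)$ and $(n,z,0)$ therefore has at most $n$ points. Let $z_n$ be the least $z$ for which there is such a chain with $n$ points. Let $\tau_n=\sqrt{2nz_n}$ be the proper time of the corresponding causal interval.

\begin{theo}\label{causal}
1) In every dimension, $z_n$ has the same law as $T_n$.

2) For $d\ge d_0$ we have $\E|\tau_n-\sqrt{2\mu}\,n|\le C_d\,n^\eps$.
\end{theo}

\noindent{\bf Proof}: Let $g_m(y)$ be the least $z$ such that $(m-\frac12,z,y)$ can be reached from the origin by a chain through the first $m-1$ hyperplanes. Thus $g_1(y)=|y|^2$. The points of the $m$'th hyperplane which can continue a chain are those with $z\ge g_m(y)$. We assign them the weights $w=z-g_m(y)$. The function $g_m$ is determined by the earlier hyperplanes, and the map $(y,z)\mapsto(y,z-g_m(y))$ preserves volume. So the pairs $(y,w)$ form a unit Poisson process $\Pi_m$ on $\R^d\times[0,\infty)$, independent of the earlier ones. We have
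\[
g_{m+1}(y')=\min_{(y,w)\in\Pi_m}\Big(g_m(y)+w+\frac12|y'-y|^2\Big),\qquad
z_n=\min_{(y,w)\in\Pi_n}\big(g_n(y)+w+|y|^2\big).
\]
Unfolding the recursion gives the definition of $T_n$, which proves 1).

By the Mecke formula, $\E e^{-2\pi F_n}\le\int e^{-2\pi A}\,dv\,dw=(2\pi)^{-n}$. Jensen's inequality and (\ref{free}) then give $\mu>0$. Now 2) follows from theorem \ref{main} and the inequality $|\tau_n-\sqrt{2\mu}\,n|\le\sqrt{2/\mu}\,|z_n-\mu n|$. {\em q.e.d}

\medskip
\noindent{\bf Remark}: Shear invariance comes from the null rotations of Minkowski space, which preserve each hyperplane $u=\mbox{const}$. If points are sprinkled throughout the space, the kinetic cost $|y'-y|^2/2(u'-u)$ involves the random coordinates $u$ as well. The change of action along a detour is then no longer affine in the path, and our proof of corollary \ref{cor} does not apply.

\section{Finer estimates for the optimal path}

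We now strengthen theorem \ref{main} to a tail bound, and estimate $D_n=\max_m|y_m|$, where $(y_m,w_m)$ are the points which attain $T_n$.

\begin{theo}\label{tails}
Let $d\ge d_0$. For all $n$ and all $t\ge0$,
\[
\Pr\big(|T_n-\mu n|\ge t\,n^\eps\big)\le C_d\,e^{-c_dt}.
\]
In particular, ${\rm Var}(T_n)\le\E(T_n-\mu n)^2\le C_d\,n^{2\eps}$.
\end{theo}

\noindent{\bf Proof}: By corollary \ref{cor}, $\Pr(X_n\ge t)$ is log-concave. We show that $\Pr(X_n\le t)$ is log-concave as well. Add a fixed path to $\Pi$. Any competitor differs from it on disjoint intervals of layers, and the effects of these intervals on the cost add up. So the path attains $T_n$ iff no replacement of an interval of layers by points of $\Pi$ lowers the cost. As in corollary \ref{cor}, the probability of this event is $\Phi(\Psi)$ with $\Psi$ affine in the positions and weights. By the Mecke formula the optimal path thus has a log-concave density. Its cost is a convex function, so Pr\'ekopa's theorem shows that $\Pr(X_n\le t)$ is log-concave.

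By theorem \ref{main} we may choose $b=C_dn^\eps$ with $\Pr(|X_n|\ge b)\le1/4$. Each of the two log-concave functions changes by a factor of at least $3$ between $-b$ and $b$. Hence $\Pr(|X_n|\ge b+2bk)\le3^{-k}$ for all $k\ge0$. {\em q.e.d}

\begin{theo}\label{wander}
Let $d\ge d_0$. For all $n$,
\[
c_d\,n^{1/2}\le\E D_n\le C_d\,n^{(1+\eps)/2}.
\]
\end{theo}

\noindent{\bf Proof}: We start with the upper bound. Join the optimal paths for $T_{in,(i+1)n}(0,0)$, $i=0,1,\ldots$, and stop after $n'\in{\cal N}$ layers. The result is a path in $\Pi$ whose mean action is at most $(n'/n+1)(\mu n+B_n)$. Let $\ell$ be the power of two in $[n,2n)$. By (\ref{free}), (\ref{key}) and theorem \ref{main}, for all powers of two $s\le\ell$,
\[
\limsup_{n'\in{\cal N}}\frac s{n'}\,\E|P_sv|^2\le q_s+\frac{4s}nB_n\le C_d\,s^\eps .
\]
By (\ref{radius}) the mean radius of the blocks is asymptotically at most $C_dn^{(1+\eps)/2}$. Each of the joined paths meets at most two blocks, and its diameter is at most twice the sum of their radii. Each block meets at most three of the paths. So the expected diameter of $\{y_1,\ldots,y_n\}$ is at most $C_dn^{(1+\eps)/2}$. Finally, $|y_1|^2\le T_n$, so $\E|y_1|\le C_d\sqrt n$.

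For the lower bound we first show that the weights on the optimal path are not all small. Let $b=10\E T_1$, so that $T_n\le bn$ with probability at least $0.9$. Let $0<\kappa<1$. By the Mecke formula and the bound $1_{A\le bn}\le e^{bn-A}$, the expected number of paths in $\Pi$ with $A\le bn$ and with at least $n/7$ weights below $\kappa$ is at most
\[
e^{bn}\,2^n(2\pi)^{dn/2}\kappa^{n/7}.
\]
We fix $\kappa$ so that this tends to $0$. Call $m$ a {\it middle} layer if $n/3\le m-\frac12\le2n/3$. For large $n$, with probability at least $0.8$, the optimal path has $w_m\ge\kappa$ in more than half of the middle layers.

Let $\Delta_m$ be the increase in $T_n$ when the point of the optimal path in layer $m$ is deleted. Given the position of this point and the rest of $\Pi$, the sum $w_m+\Delta_m$ is determined, and by the Mecke formula $w_m$ is uniform between $0$ and this sum. Let $\delta=\kappa/20$. Then $\Pr(w_m\ge\kappa,\ \Delta_m\le\delta)\le1/20$. By Markov's inequality, with probability at least $0.9$ this event occurs in at most half of the middle layers. Therefore, for large $n$,
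\begin{equation}\label{gap}
\Pr(\Delta_m>\delta\mbox{ for some middle layer } m)\ge0.7 .
\end{equation}

Let $\bar D=\E D_n$. Let $\phi:[0,n]\to\R^d$ vanish at both ends, equal a constant vector of norm $20\bar D$ on $[n/3,2n/3]$, and be linear on the two remaining intervals. Translate each layer $m$ by $-\phi(m-\frac12)$, take the optimal path of the new configuration, and translate it back. This gives a competitor for $T_n$ in $\Pi$. Its cost is the sum of a copy of $T_n$, a cross term whose mean vanishes by the symmetry $y\mapsto-y$, and a term which is at most $\frac12\int|\dot\phi|^2=1200\bar D^2/n$. So its excess over $T_n$ is nonnegative and has mean at most $1200\bar D^2/n$.

With probability at least $0.8$ both optimal paths stay at distance less than $10\bar D$ from the origin. In that event the competitor shares no point with the original optimal path in the middle layers, and its excess is at least $\Delta_m$ for every middle $m$. By (\ref{gap}), the excess is larger than $\delta$ with probability at least $1/2$. Hence $\bar D^2\ge\delta n/2400$ for large $n$. Since $\E D_n>0$ for every $n$, the theorem follows. {\em q.e.d}

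\section*{Appendix: Three standard tools}

A nonnegative function $f$ is {\it log-concave} if $f((1-t)x+tx')\ge f(x)^{1-t}f(x')^t$ for $0<t<1$. Indicators of convex sets are log-concave, and so are products of log-concave functions.

\medskip
\noindent{\bf Pr\'ekopa's theorem}, \cite{Pr}: If $f(x,x')$ is log-concave on $\R^p\times\R^{p'}$ then $\int f(x,x')\,dx'$ is log-concave on $\R^p$.

\medskip
\noindent{\bf The Mecke formula}, \cite{LP}, chapter 4, applied once in each layer: For every nonnegative measurable $f$,
\[
\E\sum_{\gamma}f(\gamma,\Pi\setminus\gamma)=\int\E f(\gamma,\Pi)\,dv\,dw,
\]
where the sum is over the paths of length $n$ in $\Pi$ and the integral is over all paths of length $n$. The passage from positions to velocities has Jacobian $1$.

\medskip
\noindent{\bf The Harris inequality}, \cite{LP}, chapter 20: An event is {\it decreasing} if it is preserved by deleting points. Decreasing events $E_1,\ldots,E_k$ of a Poisson process satisfy $\Pr(E_1\cap\cdots\cap E_k)\ge\prod_i\Pr(E_i)$.

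\begin{thebibliography}{99}

\bibitem{Al} K.S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, {\it Ann. Probab.} 25 (1997).

\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson, {\it 50 Years of First-Passage Percolation}, Amer. Math. Soc., 2017.

\bibitem{Ba1} E. Bachmat, Analysis of disk scheduling, increasing subsequences and space-time geometry, arXiv:math/0601025.

\bibitem{Ba2} E. Bachmat, Discrete spacetime and its applications, arXiv:gr-qc/0702140.

\bibitem{Bk} Y. Bakhtin, Inviscid Burgers equation with random kick forcing in noncompact setting, {\it Electron. J. Probab.} 21 (2016).

\bibitem{BCK} Y. Bakhtin, E. Cator and K. Khanin, Space-time stationary solutions for the Burgers equation, {\it J. Amer. Math. Soc.} 27 (2014).

\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, {\it J. Amer. Math. Soc.} 12 (1999).

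\bibitem{BW} F. Balabdaoui and J.A. Wellner, Chernoff's density is log-concave, {\it Bernoulli} 20 (2014).

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143, and its sequel on the variance.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, {\it Ann. Probab.} 31 (2003).

\bibitem{BB} B. Bollob\'as and G. Brightwell, Box-spaces and random partial orders, {\it Trans. Amer. Math. Soc.} 324 (1991).

\bibitem{BLMS} L. Bombelli, J. Lee, D. Meyer and R.D. Sorkin, Space-time as a causal set, {\it Phys. Rev. Lett.} 59 (1987).

\bibitem{BD} \'E. Brunet and B. Derrida, Shift in the velocity of a front due to a cutoff, {\it Phys. Rev. E} 56 (1997).

\bibitem{CD} J. Cook and B. Derrida, Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation, {\it J. Phys. A} 23 (1990).

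\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled, Minimal surfaces in random environment, arXiv:2401.06768.

\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, {\it J. Stat. Phys.} 51 (1988).

\bibitem{IB} N. Ibrahim and L. Bombelli, The Weyl tensor for gravitational-wave causal sets: thickness of geodesic analogs and geodesic deviation, arXiv:2611.09056.

\bibitem{Jo} K. Johansson, Transversal fluctuations for increasing subsequences on the plane, {\it Probab. Theory Related Fields} 116 (2000).

\bibitem{Ke} H. Kesten, On the speed of convergence in first-passage percolation, {\it Ann. Appl. Probab.} 3 (1993).

\bibitem{LP} G. Last and M. Penrose, {\it Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{LNP} C. Licea, C.M. Newman and M.S.T. Piza, Superdiffusivity in first-passage percolation, {\it Probab. Theory Related Fields} 106 (1996).

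\bibitem{NP} C.M. Newman and M.S.T. Piza, Divergence of shape fluctuations in two dimensions, {\it Ann. Probab.} 23 (1995).

\bibitem{Pr} A. Pr\'ekopa, On logarithmic concave measures and functions, {\it Acta Sci. Math. (Szeged)} 34 (1973).

\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, {\it Publ. Math. IH\'ES} 81 (1995).

\end{thebibliography}

\end{document}
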